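\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Flow around a rotating obstacle in $2$D]{Stability of the steady viscous flow around a slowly rotating obstacle in $2$D}
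\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the steady Navier--Stokes flow in the plane outside a slowly rotating obstacle of arbitrary shape is asymptotically stable under small perturbations of finite energy. We also show that smallness of a flow does not by itself imply stability: outside a disc there are unstable steady flows $V$ with $\sup|x||V(x)|$ arbitrarily small.
\end{abstract}
\maketitle

\section{Introduction}
Let $\cO\subset\R^2$ be a nonempty bounded open set with smooth boundary such that $\Omega:=\R^2\setminus\overline{\cO}$ is connected. Suppose that the body $\cO$ rotates about the origin with constant angular velocity $a\ne0$ in a viscous incompressible fluid. In the frame of the body the velocity satisfies
\begin{equation}\label{NS}
\begin{array}{ll}
\pa_tu-\Delta u-a\cR u+u\cdot\nabla u+\nabla p=0,\quad \dv u=0, & (t,x)\in(0,\infty)\times\Omega,\\
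u=ax^\perp, & (t,x)\in(0,\infty)\times\pa\Omega,\\
u(0,x)=u_0(x), & x\in\Omega,
\end{array}
\end{equation}
where $x^\perp=(-x_2,x_1)$ and $\cR u=x^\perp\cdot\nabla u-u^\perp$. We ask whether the steady solutions of \eqref{NS} are stable when $|a|$ is small.

In three dimensions, small steady flows around a fixed or a rotating body are stable \cite{BM95,HS09}. In the plane, Hishida \cite{H16} found that the rotation removes the Stokes paradox, and Higaki, Maekawa and Nakahara \cite{HMN18} constructed steady solutions for small $|a|$. These solutions behave like $\alpha x^\perp/|x|^2$ at infinity. This decay is scale critical, and Hardy's inequality $\|v/|x|\|_{L^2}\le C\|\nabla v\|_{L^2}$ fails in planar exterior domains. So the energy method does not apply, and the stability question was left open in \cite{HMN18}.

As far as we know, it has been answered only for a disc centered at the origin, by Maekawa \cite{M17}; see also \cite{LZZ25}. Higaki treated fixed domains close to the exterior of a disc \cite{Hi19}, and a disc with suction \cite{Hi23}. Guillod \cite{G17} proved stability when the critical part of the flow is a small multiple of $x/|x|^2$, and also under central symmetry. These works also leave open whether every steady flow with $\sup|x||V(x)|$ small is stable. Here we answer the first question affirmatively for all obstacles, and the second one negatively.

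For a field $V$ on $\R^2$, let $V^{(0)}$ be its average over all rotations about the origin, and put $V^{\ne}=V-V^{(0)}$.

\begin{definition}
A \emph{steady flow} is a solenoidal field $V\in H^1_{\rm loc}(\R^2)$ which equals $ax^\perp$ in $\cO$, is a time independent weak solution of \eqref{NS} in $\Omega$, and satisfies $\nabla V,\,V^{\ne}\in L^2(\R^2)$.
\end{definition}

This class contains every steady solution with finite Dirichlet integral which has the form $\alpha x^\perp/|x|^2+O(|x|^{-1-\gamma})$ with $\gamma>0$. Our main result is the following.

\begin{theorem}\label{main}
There exist $a_0,\varepsilon_0,C>0$, depending only on $\cO$, with the following properties. If $0<|a|\le a_0$, then a steady flow exists. If $V$ is any steady flow and $u_0=V+v_0$, where $v_0\in L^2_\sigma(\Omega)$ and $\|v_0\|_{L^2}\le\varepsilon_0a^6$, then the unique weak solution $u=V+v$ of \eqref{NS} satisfies
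\[
\sup_{t\ge0}\|v(t)\|_{L^2}+\Big(\int_0^\infty\|\nabla v(t)\|_{L^2}^2\,dt\Big)^{1/2}\le C|a|^{-3}\|v_0\|_{L^2},
\qquad \lim_{t\to\infty}\|v(t)\|_{L^2}=0 .
\]
\end{theorem}

The next theorem shows that a proof of Theorem~\ref{main} must use more than the size of $V$.

\begin{theorem}\label{unst}
Let $\Omega=\{|x|>1\}$. Consider the Navier--Stokes equations in a fixed frame, with the boundary values of the steady solution
\[
V(x)=\alpha\frac{x^\perp}{|x|^2}+\frac{\alpha^2}4\frac{x}{|x|^2}.
\]
For all small $\alpha>0$, the linearization at $V$ has an eigenvalue
\[
\lambda=\exp\big(-8\pi/\alpha+c_*+o(1)\big)\qquad(\alpha\to0)
\]
in $L^2_\sigma(\Omega)$, where $c_*$ is a real constant. In particular $\re\lambda>0$. Moreover $V$ is nonlinearly unstable: there are $\delta>0$ and arbitrarily small $v_0\in L^2_\sigma(\Omega)$ for which $\sup_t\|v(t)\|_{L^2}\ge\delta$.
\end{theorem}

\begin{rem}
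We follow the strategy which Katayama, Kubo and Lucente \cite{KKL12} used for exterior wave equations in $2$D. A cut-off reduces the linear estimates to estimates in the whole plane and to the decay of the local energy. We need this decay in integrated form, uniformly in $a$, and we prove it in Proposition~\ref{local}. For the disc, the role of the angular modes $\pm1$ and of exponentially small spectral parameters was discovered by Maekawa \cite{M17}. The combination with an energy method for the other spectral parameters appears in \cite{Hi19}. The new point is that the rotation keeps the two modes from being resonant at the same time. The shape of the obstacle then enters only through Green's formula.
\end{rem}

\begin{rem}
Theorem~\ref{main} is a local result, and we do not claim that the power $a^6$ is optimal. Fast rotation and large perturbations are not treated.
\end{rem}

\section{Preliminaries}
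By scaling we may assume $\overline{\cO}\subset B_1$, where $B_R=\{|x|<R\}$. Throughout, $|a|$ is small in terms of $\cO$.

\subsection{Notation}
\begin{itemize}
\item $A\lesssim B$ means $A\le CB$ with $C$ depending only on $\cO$.
\item $(r,\theta)$ are polar coordinates, $\jb x=(1+|x|^2)^{1/2}$, $\nabla^\perp=(-\pa_2,\pa_1)$, and $\curl v=\pa_1v_2-\pa_2v_1$.
\item $\|\cdot\|_q$ is the norm of $L^q(\R^2)$, $\|\cdot\|=\|\cdot\|_2$, and $\jb{\cdot,\cdot}$ is the Hermitian product. For functions of $r$, $\|\cdot\|$ is the norm of $L^2(r\,dr)$. We write $L^2L^2=L^2((0,\infty)\times\R^2)$.
\item $\cH=L^2_\sigma(\Omega)$ and $\cV=\cH\cap H^1_0(\Omega)^2$, with the $H^1$ norm. Their elements are extended by zero, and so are solenoidal in $\R^2$.
\item $\chi$ is a smooth radial function with $0\le\chi\le1$, which vanishes near $\overline{B_1}$ and equals $1$ outside $B_2$. We put $\eta_R(x)=1-\chi(x/R)$.
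\end{itemize}
If $v=0$ in $\cO$, then $\|v\|_{H^1(B_R)}\le C_R\|\nabla v\|_{L^2(B_R)}$ for $R\ge1$ by Poincar\'e's inequality. The Sobolev--Poincar\'e inequality on dyadic discs gives $\|v\|_{L^4(B_R)}\lesssim R^{5/8}\|\jb x^{-1/8}\nabla v\|$, and hence
\begin{equation}\label{sob}
\|\jb x^{-9/8}v\|_4\lesssim\|\jb x^{-1/8}\nabla v\| .
\end{equation}

\subsection{Angular modes}
Let $v=\nabla^\perp\psi$ be solenoidal in $\R^2$, with $\int_{B_2}\psi=0$, and let $\omega=\curl v=\Delta\psi$. We write
\[
\psi=\sum_n\psi_n(r)e^{in\theta},\qquad \omega=\sum_n\omega_n(r)e^{in\theta},\qquad v^{(n)}=\nabla^\perp(\psi_ne^{in\theta}).
\]
Since $\cR\nabla^\perp\psi=\nabla^\perp\pa_\theta\psi$, we have $\cR v^{(n)}=inv^{(n)}$. Distinct modes are orthogonal in $L^2$ and $H^1$ with radial weights. For $n=\pm1$,
\begin{equation}\label{Nn}
\omega_n=N_n',\qquad\text{where } N_n:=\psi_n'+\psi_n/r .
\end{equation}
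Put $v^*=v-v^{(1)}-v^{(-1)}$. The Cartesian components of $v^*$ have mean zero on each circle $|x|=r$. Therefore
\begin{equation}\label{hardy}
\|v^*/r\|_{L^2(E)}\le\|\nabla v^*\|_{L^2(E)}
\end{equation}
for each rotation invariant set $E$.

The cut-off field $\widetilde v:=\nabla^\perp(\chi\psi)$ is formed mode by mode, and it belongs to $\cV$ if $v\in H^1(\R^2)$. The difference $v-\widetilde v$ is supported in $\overline{B_2}$, and
\begin{equation}\label{cut}
\|v-\widetilde v\|_{H^1}\lesssim\|v\|_{H^1(B_2)} .
\end{equation}

\subsection{Weak solutions}\label{weak}
Let $\cD=\{v\in\cV:\cR v\in\cV^*\}$, with the graph norm. We have
\begin{equation}\label{skew}
\re\jb{\cR v,v}=0,\qquad v\in\cD .
\end{equation}
To see this, approximate the second factor in $\cV$ by $(v-\widetilde v)+\sum_{|n|\le N}\widetilde v^{(n)}$. For such test fields $\cR$ can be integrated by parts, and the real parts cancel in the limit.

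Put $D=\pa_t-a\cR$. Suppose $v,w\in L^2(0,T;\cV)$ and $Dv,Dw\in L^2(0,T;\cV^*)$. Mollification in time and \eqref{skew} show that $v,w\in C([0,T];\cH)$ and
\begin{equation}\label{prod}
\frac d{dt}\jb{v,w}=\jb{Dv,w}+\jb{v,Dw}.
\end{equation}
For a field $V\in L^4(\Omega)$ with $\dv V=0$, put $\cL v=-\Delta v+\dv(V\otimes v+v\otimes V)$ and consider
\begin{equation}\label{lin}
Dv+\cL v+\nabla p=\dv G,\qquad v(0)=v_0\in\cH .
\end{equation}
The perturbation $v=u-V$ of a steady flow solves \eqref{lin} with $G=-v\otimes v$.

By \eqref{prod} and the inequality $\|v\|_4^2\lesssim\|v\|\|\nabla v\|$, the classical Galerkin theory in $2$D applies unchanged. Both the nonlinear problem and the linear problem with $G\in L^2L^2$ have a unique global weak solution in $C([0,\infty);\cH)\cap L^2_{\rm loc}([0,\infty);\cV)$. If $\|V\|_{L^4(\Omega)}\lesssim1$, the solution of \eqref{lin} satisfies
\begin{equation}\label{crude}
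\frac d{dt}\|v\|^2+\|\nabla v\|^2\lesssim\|v\|^2+\|G\|^2 ,
\end{equation}
and in the nonlinear case the last term can be omitted. In the same way, $\lambda-a\cR-\Delta:\cD\to\cV^*$ is an isomorphism for $\re\lambda>0$.

\subsection{Estimates for the steady flow and for the resolvent}
The following facts are proved in the Appendix.

\begin{proposition}\label{steady}
For small $|a|\ne0$ a steady flow exists. Every steady flow can be written as
\[
V=V_0+W,\qquad V_0=\alpha\chi(2x)\frac{x^\perp}{|x|^2},
\]
where $1\lesssim\alpha/a\lesssim1$ and $\|\jb x^{5/4}W\|_4\lesssim|a|^{1/8}$.
\end{proposition}

In particular $\|V\|_4\lesssim1$. By \eqref{sob},
\begin{equation}\label{W}
\|\jb x^{1/8}W\otimes v\|\lesssim|a|^{1/8}\|\jb x^{-1/8}\nabla v\|,\qquad v\in\cV .
\end{equation}
The key linear estimate is the following.

\begin{theorem}\label{res}
Let $|a|\ne0$ be small and let $V$ be a steady flow. If $\re\lambda>0$, $G\in L^2$, and $v\in\cV$ is a weak solution of
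\[
\lambda v-a\cR v+\cL v+\nabla p=\dv G\quad\text{in }\Omega,
\]
then $\|\nabla v\|\lesssim|a|^{-3}\|G\|$.
\end{theorem}

Its proof is postponed to Section~\ref{sres}.

\section{The abstract argument for the proof of stability}
For $0<T\le\infty$ we put
\[
\mathcal E(T)=\sup_{0\le t<T}\|v(t)\|+\Big(\int_0^T\|\nabla v\|^2dt\Big)^{1/2}.
\]

\begin{claim}\label{claim}
Let $|a|\ne0$ be small, let $V$ be a steady flow, and let $G\in L^2L^2$. Then the solution of \eqref{lin} satisfies
\[
\mathcal E(\infty)\lesssim|a|^{-3}\big(\|v_0\|+\|G\|_{L^2L^2}\big),\qquad\lim_{t\to\infty}\|v(t)\|=0 .
\]
\end{claim}

We first deduce Theorem~\ref{main} from the claim. Let $v$ solve the nonlinear problem. We apply the claim with $G=-v\otimes v$ for $t<T$ and $G=0$ for $t>T$. Since $\|G\|_{L^2L^2}\lesssim\mathcal E(T)^2$, we get
\[
\mathcal E(T)\le C_1|a|^{-3}\big(\|v_0\|+\mathcal E(T)^2\big),
\]
where we may assume $C_1\ge1$. The function $\mathcal E$ is continuous and $\mathcal E(0+)=\|v_0\|$. If $4C_1^2a^{-6}\|v_0\|<1$, it follows that $\mathcal E(\infty)\le2C_1|a|^{-3}\|v_0\|$. Then $v\otimes v\in L^2L^2$, and the second part of the claim gives $\|v(t)\|\to0$.

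So Theorem~\ref{main} is reduced to Claim~\ref{claim}, which we prove next.

\section{Energy estimates for the linearized problem}
\subsection{The case of zero initial data}
\begin{lemma}\label{zero}
If $v_0=0$, then $\|\nabla v\|_{L^2L^2}\lesssim|a|^{-3}\|G\|_{L^2L^2}$.
\end{lemma}

\begin{proof}
Multiplication by $V\in L^4$ is compact from $\cV$ to $L^2$. Hence $\lambda-a\cR+\cL:\cD\to\cV^*$ is Fredholm of index zero for $\re\lambda>0$. It is injective by Theorem~\ref{res}, so it has an inverse which is holomorphic in this half plane.

By \eqref{crude}, the Laplace transform $\widehat v(\lambda)$ exists for large $\re\lambda$, and it equals $(\lambda-a\cR+\cL)^{-1}\dv\widehat G(\lambda)$. Thus $\nabla\widehat v$ extends holomorphically to $\re\lambda>0$, with $\|\nabla\widehat v(\lambda)\|\lesssim|a|^{-3}\|\widehat G(\lambda)\|$. The Paley--Wiener theorem gives the result.
\end{proof}

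\subsection{Extension of the initial data}
We need an extension of the data for which Hardy's inequality holds after integration in time.

\begin{lemma}\label{lift}
Let $|a|\le1$ and $w_0\in\cV$. There is $w\in C([0,\infty);\cH)\cap L^2_{\rm loc}([0,\infty);\cV)$ such that $w(0)=w_0$, $Dw=\nabla^\perp q$ for some $q$, and
\[
\sup_{t>0}\big(\|w(t)\|+t^{1/2}\|\nabla w(t)\|\big)+\|\nabla w\|_{L^2L^2}+\|w/\jb x\|_{L^2L^2}+\|q\|_{L^2L^2}\lesssim\|w_0\|_{H^1}.
\]
\end{lemma}

\begin{proof}
Write $w_0=\nabla^\perp\psi$ with $\int_{B_2}\psi=0$, and let $\psi^*$ be $\psi$ without its modes $\pm1$. Put $\Psi^*=e^{t\Delta}\psi^*$. For $n=\pm1$ we run the heat flow in the mode $2n$ instead of $n$; that is, we define $\Psi_n$ by
\[
\Psi_n(t,r)e^{2in\theta}=e^{t\Delta}\big(\psi_n(r)e^{2in\theta}\big).
\]
The gradients of these three initial functions have $L^2$ norms $\lesssim\|w_0\|$. By \eqref{hardy},
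\[
\|\nabla\Psi^*/r\|\lesssim\|\nabla^2\Psi^*\|,\qquad
\|\Psi_n''\|+\|\Psi_n'/r\|+\|\Psi_n/r^2\|\lesssim\|\nabla^2(\Psi_ne^{2in\theta})\| .
\]
Set
\[
\Psi=\Psi^*(t,r,\theta+at)+\sum_{n=\pm1}\Psi_n(t,r)e^{in(\theta+at)},\qquad q_0=(\pa_t-a\pa_\theta)\Psi .
\]
The usual estimates for the heat flow give $\|\nabla\Psi(t)\|\lesssim\|w_0\|$. They also show that $\|\nabla^2\Psi\|+\|\nabla\Psi/r\|+\|q_0\|$ is $\lesssim t^{-1/2}\|w_0\|$, and that its norm in $L^2(0,\infty)$ is $\lesssim\|w_0\|$.

Let $m(t)$ be the mean of $\Psi(t)$ over $B_2$. Then $m(0)=0$, $|m'|\lesssim\|q_0\|$, and $\|\Psi-m\|_{H^2(B_2)}\lesssim\|\nabla^2\Psi\|+\|\nabla\Psi/r\|$. Therefore
\begin{align*}
w&=\nabla^\perp\big(\chi(\Psi-m)+e^{-t}(1-\chi)\psi\big),\\
q&=\chi q_0+(1-\chi)m'-e^{-t}(1-\chi)(\psi+a\pa_\theta\psi)
\end{align*}
have the required properties.
\end{proof}

\subsection{Conclusion of the proof of Claim~\ref{claim}}
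Put $\Theta=\|v_0\|+\|G\|_{L^2L^2}$. By \eqref{crude} we have $\mathcal E(1)\lesssim\Theta$, and there is $t_0\in(0,1)$ with $\|v(t_0)\|_{H^1}\lesssim\Theta$. Let $w$ be the extension of $v(t_0)$ from Lemma~\ref{lift}. By \eqref{W} and $|V_0|\lesssim\jb x^{-1}$, we can write $Dw+\cL w=\dv G_1$ with $\|G_1\|_{L^2L^2}\lesssim\Theta$. Lemma~\ref{zero}, applied to $v(t_0+\cdot)-w$, gives
\begin{equation}\label{grad}
\|\nabla v\|_{L^2L^2}\lesssim|a|^{-3}\Theta .
\end{equation}

To estimate $\|v(t)\|$ we use duality. Let $\|w_0\|_{H^1}\le1$, and now let $w$ be the extension of $w_0$ with $a$ replaced by $-a$. We have
\[
\dv(V_0\otimes v+v\otimes V_0)=\nabla(V_0\cdot v)+(\curl v)V_0^\perp+(\curl V_0)v^\perp ,
\]
and $\curl V_0$ is supported in $\overline{B_1}$. Together with \eqref{W} this gives
\[
|\jb{\cL v,w}|\lesssim\|\nabla v\|\big(\|\nabla w\|+\|w/\jb x\|\big).
\]
Also $|\jb{v,\nabla^\perp q}|\lesssim\|\nabla v\|\|q\|$. We apply \eqref{prod} to $v(t)$ and $w(T-t)$ on $[T_0,T]$ and find
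\begin{equation}\label{dual}
\|v(T)\|_{\cV^*}\lesssim\sup_{w_0}|\jb{v(T_0),w(T-T_0)}|+\Big(\int_{T_0}^\infty\big(\|\nabla v\|^2+\|G\|^2\big)dt\Big)^{1/2}.
\end{equation}
The choice $T_0=0$ gives $\|v(T)\|_{\cV^*}\lesssim|a|^{-3}\Theta$.

For fixed $T_0$, the supremum in \eqref{dual} tends to $0$ as $T\to\infty$. Indeed, $v(T_0)$ can be approximated in $\cH$ by compactly supported fields, while $\|w(t)\|\lesssim1$ and $\|w(t)\|_{L^2(B_R)}\le C_Rt^{-1/2}$. Letting then $T_0\to\infty$, we obtain $\|v(T)\|_{\cV^*}\to0$.

Finally, $\|v\|^2\le\|v\|_{\cV^*}\|v\|_{H^1}$ implies $\|v\|\lesssim\|v\|_{\cV^*}+\|\nabla v\|$. So \eqref{crude} gives, for $t\ge1$,
\[
\|v(t)\|^2\lesssim\int_{t-1}^t\big(\|v\|_{\cV^*}^2+\|\nabla v\|^2+\|G\|^2\big)ds .
\]
Together with \eqref{grad}, this proves the claim.

\section{Proof of the resolvent estimate}\label{sres}
We first replace $V$ by $V_0$, where $\alpha/a$ lies between the two constants of Proposition~\ref{steady}. Put
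\[
\fa(v,w)=\lambda\jb{v,w}-a\jb{\cR v,w}+\jb{\nabla v,\nabla w}-\jb{V_0\otimes v+v\otimes V_0,\nabla w}.
\]
Until Subsection~\ref{end} we assume that $\re\lambda>0$ and that $v\in\cD$ satisfies
\begin{equation}\label{model}
\fa(v,w)=-\jb{G,\nabla w}\qquad\text{for all }w\in\cV .
\end{equation}
Distinct modes are orthogonal with respect to $\fa$.

\subsection{Spectral parameters away from zero}
\begin{lemma}\label{large}
Let $c>0$. If $|\lambda|\ge c$ and $|a|$ is small in terms of $c$, then $\|\nabla v\|\le C_c\|G\|$.
\end{lemma}

\begin{proof}
Put $\Theta=\|G\|+|a|\|v/\jb x\|$. Taking $w=v$ in \eqref{model} and using \eqref{skew}, we get $\|\nabla v\|\lesssim\Theta$.

Next take $w=\widetilde v^{(n)}$ with $n=\pm1$. By \eqref{cut} we have $\|\nabla w\|\lesssim\Theta$ and $\jb{v,w}=\|v^{(n)}\|^2+O(\Theta^2)$. Equation \eqref{model} gives $|\lambda-ian||\jb{v,w}|\lesssim\Theta^2$. Since $|\lambda-ian|\ge c/2$, we obtain $\|v^{(n)}\|\le C_c\Theta$. With \eqref{hardy} this yields $\|v/\jb x\|\le C_c\Theta$. Hence $\Theta\le2\|G\|$ for small $|a|$.
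\end{proof}

\subsection{Estimates in the whole plane}
In $r>1$ we have $\curl V_0=0$, so that
\[
(\lambda-a\pa_\theta-\Delta+\alpha r^{-2}\pa_\theta)\omega=\curl\dv G .
\]
For $n=\pm1$ we put
\[
\kappa=\sqrt{\lambda-ian},\qquad\xi=\sqrt{1+in\alpha},\qquad\mu=\xi-1,\qquad H=-\pa_r^2-\frac1r\pa_r+\frac{\xi^2}{r^2},
\]
with the principal square roots. Then $|\arg\kappa|<\pi/4$ and $\re\mu=\alpha^2/8+O(\alpha^4)>0$. If $\chi\varphi(r)e^{-in\theta}\in H^2(\R^2)$, the vorticity equation gives
\begin{equation}\label{test}
2\pi\int_0^\infty\omega_n\,(\kappa^2+H)(\chi\varphi)\,r\,dr=\int G:\nabla\nabla^\perp(\chi\varphi e^{-in\theta})\,dx .
\end{equation}

\begin{lemma}\label{radial}
Let $\gamma\in\{0,1/8\}$ and $h\in C_0^\infty(0,\infty)$. Let $\varphi$ be the solution of $(\kappa^2+H)\varphi=h$ with $\varphi,\varphi',\varphi/r\in L^2(r\,dr)$. Then
\[
\|r^\gamma\varphi''\|+\|r^{\gamma-1}\varphi'\|+\|r^{\gamma-2}\varphi\|\lesssim(\gamma+\alpha^2)^{-1}\|r^\gamma h\| .
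\]
\end{lemma}

\begin{proof}
The solution exists by the Lax--Milgram lemma. It is a multiple of the Bessel function $I_\xi(\kappa r)$ near $0$, and of $K_\xi(\kappa r)$ near $\infty$. We multiply the equation by $r^{2\gamma}\overline\varphi$ and integrate against $r\,dr$. With $Q=\|r^\gamma\varphi'\|^2+\|r^{\gamma-1}\varphi\|^2$, the real and imaginary parts give
\begin{align*}
\re\kappa^2\,\|r^\gamma\varphi\|^2+(1-\gamma)Q&\le\|r^\gamma h\|\|r^\gamma\varphi\|,\\
|\im\kappa^2|\,\|r^\gamma\varphi\|^2&\le(\gamma+|\alpha|)Q+\|r^\gamma h\|\|r^\gamma\varphi\| .
\end{align*}
Hence $|\kappa|^2\|r^\gamma\varphi\|\lesssim\|r^\gamma h\|$, and so $\|r^\gamma H\varphi\|\lesssim\|r^\gamma h\|$.

Put $s=\log r$ and $y=r^{\gamma-1}\varphi$. Then $y\in L^2(ds)$, because $\re\xi>1$, and
\[
\big(\xi^2-(\pa_s+1-\gamma)^2\big)y=r^{1+\gamma}H\varphi .
\]
The symbol of this operator is $(\mu+\gamma-i\tau)(\mu+2-\gamma+i\tau)$. Its modulus is $\gtrsim(\re\mu+\gamma)(1+\tau^2)$. Plancherel's theorem completes the proof.\end{proof}

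We can now estimate the solution by its local energy.

\begin{lemma}\label{outer}
If $|\lambda|\le1$, then
\[
\|\nabla v^*\|+\|\jb x^{-1/8}\nabla v\|+\alpha^2\|\nabla v\|\lesssim\|G\|+\|v\|_{H^1(B_2)} .
\]
\end{lemma}

\begin{proof}
Let $v_N$ be the sum of the modes of $v$ with $|n|\le N$ and $n\ne\pm1$, and take $w=\widetilde{v_N}$ in \eqref{model}. Then $\fa(v,w)=\fa(w,w)+\fa(v_N-w,w)$. By \eqref{hardy}, $\re\fa(w,w)\ge\frac12\|\nabla w\|^2$. By \eqref{cut}, $|\fa(v_N-w,w)|\lesssim\|v\|^2_{H^1(B_2)}$. Letting $N\to\infty$, we get the bound for $\nabla v^*$.

For $n=\pm1$ we use \eqref{test} with $\varphi$ from Lemma~\ref{radial}. Since $(\kappa^2+H)(\chi\varphi)=\chi h+[H,\chi]\varphi$, and $r^\gamma\ge1$ on the support of $\chi$,
\[
\Big|\int_0^\infty\chi\omega_nh\,r\,dr\Big|\lesssim(\gamma+\alpha^2)^{-1}\big(\|G\|+\|v\|_{H^1(B_2)}\big)\|r^\gamma h\| .
\]
This bounds $\|r^{-\gamma}\chi\omega_n\|$ for $\gamma=0$ and $\gamma=1/8$. Finally, $\|\jb x^{-\gamma}\nabla v\|\lesssim\|\jb x^{-\gamma}\omega\|$ by the Calder\'on--Zygmund inequality with the $A_2$ weight $\jb x^{-2\gamma}$.
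\end{proof}

The following function will detect the resonances.

\begin{lemma}\label{special}
Let $|\kappa|\le1/4$. There is a solution of $(\kappa^2+H)\varphi=1/r$ such that, for $j=0,1,2$,
\begin{align}
\varphi(r)&=r\,\frac{1-e^{\mu(\ell+\log\kappa+\log r)}}{\xi^2-1}+\varphi_1(r),\quad|\varphi_1^{(j)}(r)|\lesssim|\kappa|r^{2-j}&&(|\kappa|r\le1),\label{near}\\
|\varphi^{(j)}(r)|&\lesssim|\kappa|^{-2}r^{-1-j}&&(|\kappa|r\ge1).\label{far}
\end{align}
Here $\ell=\ell(\xi)$ is holomorphic near $\xi=1$, and $\ell(1)$ is real.
\end{lemma}

\begin{proof}
For $\re y>0$ put
\[
\Phi(y)=\int_0^{\pi/2}e^{-y\cos t}\cos\big(\xi(\tfrac\pi2-t)\big)dt-\sin\frac{\pi\xi}2\int_0^\infty e^{-y\cosh t-\xi t}dt .
\]
The operator $y^2\pa_y^2+y\pa_y-y^2$ acts as $-\pa_t^2$ on $e^{-y\cos t}$ and as $\pa_t^2$ on $e^{-y\cosh t}$. Integrating by parts twice, we find $y^2\Phi''+y\Phi'-(y^2+\xi^2)\Phi=-y$. So $\varphi(r)=\kappa^{-1}\Phi(\kappa r)$ solves the equation.

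We have $\Phi(y)=\int_0^\infty e^{-yp}m(p)\,dp$, where
\[
m(p)=\frac{\cos(\xi\arcsin p)}{\sqrt{1-p^2}}\quad(p<1),\qquad
m(p)=-\sin\frac{\pi\xi}2\,\frac{(p+\sqrt{p^2-1})^{-\xi}}{\sqrt{p^2-1}}\quad(p>1).
\]
Since $|\arg\kappa|<\pi/4$, this gives \eqref{far}.

Elementary integration in the variable $t$ gives $\int m\,dp=0$ and $\int p\,m\,dp=(1-\xi^2)^{-1}$. Put $\sigma=2^{-\xi}\sin(\pi\xi/2)$ and $m_1=m+\sigma p^{-1-\xi}$. Then $\int_0^\infty p^2|m_1|\,dp\lesssim1$, uniformly for $\xi$ near $1$. For $E(y)=e^{-y}-1+y$ and $1<\re\xi<2$ we have $\int_0^\infty E(yp)p^{-1-\xi}dp=\Gamma(-\xi)y^\xi$. Thus
\[
\Phi(y)=\frac y{\xi^2-1}-\sigma\Gamma(-\xi)y^\xi+\int_0^\infty E(yp)m_1(p)\,dp .
\]
The $j$-th derivative of the last term is $O(|y|^{2-j})$. The function
\[
(\xi^2-1)\sigma\Gamma(-\xi)=\sigma\Gamma(2-\xi)(\xi+1)/\xi
\]
is holomorphic near $\xi=1$, real for real $\xi$, and equal to $1$ at $\xi=1$. Writing it as $e^{\mu\ell(\xi)}$, we obtain \eqref{near}.
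\end{proof}

We put
\begin{equation}\label{z}
z=z_n:=\frac{1-e^{\mu(\ell+\log\kappa)}}\mu .
\end{equation}
Since $|1-\mu z|\lesssim1$, formula \eqref{near} gives, in $C^2([1,2])$,
\begin{equation}\label{loc}
\varphi(r)=\frac r{\xi+1}\Big(z-(1-\mu z)\frac{r^\mu-1}\mu\Big)+O(|\kappa|).
\end{equation}
Moreover $|\nabla^2(\varphi e^{-in\theta})|\lesssim|\varphi''|+|(\varphi/r)'|$. This is $\lesssim(|\kappa|r)^{\re\mu}/r$ for $|\kappa|r\le1$, and $\lesssim|\kappa|^{-2}r^{-3}$ for $|\kappa|r\ge1$. Hence
\begin{equation}\label{hess}
\|r^{-1/8}\nabla^2(\varphi e^{-in\theta})\|_{L^2(r>1)}+|\alpha|\,\|\nabla^2(\varphi e^{-in\theta})\|_{L^2(r>1)}\lesssim1 .
\end{equation}

\subsection{The local energy estimate}
\begin{proposition}\label{local}
There is $c\in(0,1)$ such that, if $0<|a|\le c$, $|\lambda|\le c$ and $G=G'+G''$, then
\[
\|v\|_{H^1(B_2)}\lesssim\|\jb x^{1/8}G'\|+|\alpha|^{-1}\|G''\| .
\]
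\end{proposition}

\begin{proof}
Suppose not. Then there is a sequence of problems \eqref{model} along which
\[
a\to0,\quad\lambda\to0,\quad\|v\|_{H^1(B_2)}=1,\quad\Theta:=\|\jb x^{1/8}G'\|+|\alpha|^{-1}\|G''\|\to0 .
\]
We omit the index of the sequence. By Lemma~\ref{outer} we may assume that $v\to U$ weakly in $H^1_{\rm loc}(\R^2)$. The limit vanishes in $\cO$, solves the homogeneous Stokes system in $\Omega$, and satisfies $\nabla U^*\in L^2$ and $\jb x^{-1/8}\nabla U\in L^2$.

Let $\psi^\infty,\omega^\infty,N_n^\infty$ be the quantities attached to $U$. The function $\omega^\infty$ is harmonic in $r>1$. The integrability conditions and \eqref{Nn} give, for $r>1$,
\begin{equation}\label{AB}
\omega_0^\infty=0,\qquad\omega_n^\infty=\frac{2A_n}r,\qquad N_n^\infty=2A_n\log r+b_n\qquad(n=\pm1),
\end{equation}
with constants $A_n,b_n\in\mathbb C$. Passing to a subsequence, for each $n=\pm1$ either $|z_n|\to\infty$, or $z_n\to z_n^\infty\in\mathbb C$. In the second case we call $n$ \emph{resonant}.

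\smallskip
\emph{Step 1. At most one $n$ is resonant, and then $|\im z_n^\infty|\ge3\pi/4$.}
Let $n$ be resonant. Then $\mu z\to0$, and \eqref{z} gives
\[
\ell+\log\kappa=\frac{2\pi ik}\mu-z+o(1)
\]
for some integers $k$. Since $\kappa\to0$, eventually $k\ne0$. We have $1/\mu=(\xi+1)/(in\alpha)$ and $2\re\xi\,\im\xi=n\alpha$. The imaginary and real parts of the last display therefore give
\[
\im z=\frac{\pi k}{\re\xi}-\arg\kappa+o(1),\qquad\big|\log|\kappa|\big|\ge\frac{4\pi}{|\alpha|}-O(1).
\]
The first relation and $|\arg\kappa|<\pi/4$ show that $|\im z_n^\infty|\ge3\pi/4$. The second shows that $|\lambda-ian|\le Ce^{-8\pi/|\alpha|}$. This cannot hold for both signs of $n$, because $|\alpha|\lesssim|a|\to0$.

\smallskip
\emph{Step 2. We have $A_n=0$ if $n$ is not resonant, and $b_n=(1-2z_n^\infty)A_n$ if $n$ is resonant.}
Let $\varphi$ be the function of Lemma~\ref{special}. We apply \eqref{test} to $\eta_R\varphi$ and let $R\to\infty$. The terms containing derivatives of $\eta_R$ disappear by \eqref{far}. Since $N_n\in L^2(r\,dr)$, we have
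\[
\int\eta_R\chi\,\omega_n\,dr=-\int(\eta_R\chi)'N_n\,dr\longrightarrow-\int\chi'N_n\,dr .
\]
Using \eqref{loc} and \eqref{hess} for the right side of \eqref{test}, we obtain
\begin{equation}\label{key}
\Big|\int_1^2\omega_n\,[H,\chi]\varphi\,r\,dr-\int_1^2\chi'N_n\,dr\Big|\lesssim(1+|z|)\Theta .
\end{equation}
Here $[H,\chi]\varphi=-\chi''\varphi-2\chi'\varphi'-\chi'\varphi/r$. So for each smooth $g$, \eqref{AB} and an integration by parts give
\[
\int_1^2\omega_n^\infty\,[H,\chi]g\,r\,dr=-2A_n\int_1^2\chi'\Big(g'+\frac gr\Big)dr .
\]
If $|z|\to\infty$, then $\varphi/z\to r/2$ by \eqref{loc}. Dividing \eqref{key} by $|z|$, we find $A_n=0$.

If $n$ is resonant, then $\varphi\to g=r(z_n^\infty-\log r)/2$, and $g'+g/r=z_n^\infty-\log r-\frac12$. The logarithms cancel in the limit of \eqref{key}, which reads $-2A_nz_n^\infty+A_n-b_n=0$.

\smallskip
\emph{Step 3. We have $U=0$.}
Testing the Stokes system with $\nabla^\perp(\eta_R\overline{\psi^\infty})$, we get
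\[
\int\eta_R|\omega^\infty|^2dx+\int\omega^\infty\big(2\nabla\eta_R\cdot\nabla\overline{\psi^\infty}+\overline{\psi^\infty}\Delta\eta_R\big)dx=0 .
\]
We split the second integral into modes. The mode $0$ contributes nothing, by \eqref{AB}. The modes $|n|\ge2$ contribute $O(\|\nabla U^*\|^2_{L^2(R<r<2R)})=o(1)$, by \eqref{hardy} and Poincar\'e's inequality on circles. The remaining two are computed from \eqref{AB}. As $R\to\infty$, we obtain
\begin{equation}\label{green}
\int\eta_R|\omega^\infty|^2dx+4\pi\sum_{n=\pm1}A_n\int\eta_R'\big(2\overline{A_n}\log r+\overline{b_n}\big)dr=o(1).
\end{equation}
The imaginary part gives $\sum_n\im(A_n\overline{b_n})=0$. By Steps 1 and 2, this sum has at most one nonzero term, namely $2|A_n|^2\im z_n^\infty$ for the resonant $n$. Hence $A_1=A_{-1}=0$. Now \eqref{green} gives $\omega^\infty=0$ in $\R^2$. So $U$ is harmonic in $\R^2$, and it vanishes because it vanishes in $\cO$.

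\smallskip
\emph{Step 4. The contradiction.}
The sequence $v$ is bounded in $H^1(B_6)$, and by Step 3 it tends to $0$ in $L^2(B_6)$. Thus $\psi\to0$ in $H^1(B_6)$. We take $w=\nabla^\perp(\eta_3\psi)$ in \eqref{model}. Since $\lambda,a,\alpha$ and $\|G\|$ tend to $0$, we get $\int\eta_3|\omega|^2dx\to0$. Interior regularity for $\Delta\psi=\omega$ now gives $\|v\|_{H^1(B_2)}\to0$, contrary to the normalization.
\end{proof}

\subsection{Proof of Theorem~\ref{res}}\label{end}
The solution $v$ belongs to $\cD$, and it satisfies \eqref{model} with $G$ replaced by $G'+G$, where $G'=-(W\otimes v+v\otimes W)$. Let $c$ be the constant of Proposition~\ref{local}.

If $|\lambda|\ge c$, then Lemma~\ref{large} and \eqref{W} give $\|\nabla v\|\lesssim\|G\|+|a|^{1/8}\|\nabla v\|$, which suffices.

If $|\lambda|\le c$, then Lemma~\ref{outer}, Proposition~\ref{local} and \eqref{W} give
\begin{align*}
\|\jb x^{-1/8}\nabla v\|+\alpha^2\|\nabla v\|&\lesssim\|\jb x^{1/8}G'\|+|\alpha|^{-1}\|G\|\\
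&\lesssim|a|^{1/8}\|\jb x^{-1/8}\nabla v\|+|\alpha|^{-1}\|G\| .
\end{align*}
For small $|a|$ the first term on the right is absorbed. Since $|\alpha|\gtrsim|a|$, the theorem follows. \qed

\section{Proof of the instability}
We prove Theorem~\ref{unst}. Put
\[
\beta=\frac{\alpha^2}4,\qquad\xi=\sqrt{1+i\alpha+\beta^2/4},\qquad\nu=\xi-1-\frac\beta2 .
\]
With this choice of $\beta$ the terms of order $\alpha^2$ cancel, and $\nu=i\alpha/2+O(\alpha^3)$.

Let $|\arg\kappa|<\pi/4$, $\lambda=\kappa^2$ and $\omega_1(r)=r^{\beta/2}K_\xi(\kappa r)$. By Bessel's equation, $\omega=\omega_1e^{i\theta}$ solves $\lambda\omega-\Delta\omega+V\cdot\nabla\omega=0$. Suppose that
\begin{equation}\label{disp}
\int_1^\infty\omega_1\,dr=0 .
\end{equation}
Put $N(r)=-\int_r^\infty\omega_1\,d\rho$ and $\psi_1(r)=r^{-1}\int_1^rN(\rho)\rho\,d\rho$. Then $\psi_1(1)=\psi_1'(1)=0$, so $v=\nabla^\perp(\psi_1e^{i\theta})$ belongs to $\cV\cap H^2(\Omega)$. By \eqref{Nn}, $\curl v=\omega$. Since $\curl V=0$, the field $\lambda v+\cL v$ has zero curl. It also has zero circulation, since it lies in the mode $1$. So it is a gradient, and $\lambda$ is an eigenvalue.

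It remains to solve \eqref{disp}. Let $F(y)=y^{\beta/2}K_\xi(y)/(2^{\xi-1}\Gamma(\xi))$. Then $F(y)=y^{-1-\nu}+O(1)$ for $|y|\le1$ and $|\arg y|\le\pi/4$, uniformly for small $\alpha$. After a deformation of the path, \eqref{disp} becomes the vanishing of
\[
\int_\kappa^1F\,dy+\int_1^\infty F\,dy=\frac{\kappa^{-\nu}-1}\nu+c(\alpha)+O(|\kappa|),
\]
where
\[
c(\alpha)=\int_0^1(F-y^{-1-\nu})\,dy+\int_1^\infty F\,dy .
\]
The function $c(\alpha)$ is continuous at $\alpha=0$, and $c(0)$ is real.

Substitute $\kappa=\exp(-2\pi i/\nu-s)$ with $|s+c(0)|\le1/2$. Since $2\pi i/\nu=4\pi/\alpha+O(\alpha)$, we have $|\arg\kappa|<\pi/4$ for small $\alpha$, and $\kappa\to0$. Also $\kappa^{-\nu}=e^{\nu s}$. Hence the expression above is a holomorphic function of $s$ which converges uniformly to $s+c(0)$ as $\alpha\to0$. By Rouch\'e's theorem it has a zero $s=-c(0)+o(1)$. This gives the eigenvalue, with $c_*=2c(0)$.

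For the nonlinear statement we use Subsection~\ref{weak} with $a=0$. Let $T$ and $M$ be the time one maps on $\cH$ of the nonlinear and of the linearized problem. By \eqref{crude},
\[
\|T(v_0)-Mv_0\|\lesssim\|v\otimes v\|_{L^2((0,1)\times\Omega)}\lesssim\|v_0\|^2 .
\]
The spectral radius of $M$ is at least $e^{\re\lambda}>1$. Theorem 5.1.5 of \cite{He81} states that $0$ is an unstable fixed point of any continuous map $T(x)=Mx+O(\|x\|^2)$ of a Banach space, if $M$ is a bounded linear operator with spectral radius greater than $1$. This completes the proof. \qed

\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix: Existence and decay of the steady flow}
We prove Proposition~\ref{steady}. The mechanism is the damping of the nonradial modes by the rotation, as in \cite{H16,HMN18}. Below, $\cR^{-1}$ and $\pa_\theta^{-1}$ denote division of the mode $n\ne0$ by $in$.

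\smallskip
\emph{Step 1. Energy bounds and existence.}
Let $V$ be a steady flow. Its radial part is $V^{(0)}=f(r)x^\perp/r$, and $\|f\|_\infty\lesssim\|\nabla V\|$. Since $V^{(0)}\cdot\nabla V^{(0)}$ is a gradient, the weak equation reads
\begin{equation}\label{st}
\jb{\nabla V,\nabla w}-a\jb{\cR V,w}-\jb{Q,\nabla w}=0,\qquad Q=V\otimes V-V^{(0)}\otimes V^{(0)} .
\end{equation}
Here $\|Q\|\lesssim\|\nabla V\|\|V^{\ne}\|$.

We may use solenoidal test fields $w$ which vanish in $\cO$ and satisfy $\nabla w,w^{\ne}\in L^2$. To do so, we multiply $w^{(0)}$ and the stream function of $w^{\ne}$ by $\eta_R$, and let $R\to\infty$. For the two fields used below, the resulting errors in the rotation term are $O(\|V^{\ne}\|^2_{L^2(r>R)})$. The same cut-off shows that $\jb{Q,\nabla V}=0$, because the radial component of $V$ is that of $V^{\ne}$.

First take $w=V-Z_\rho$, where $Z_\rho=a\eta_\rho x^\perp$ and $\rho\ge1$. This gives
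\begin{equation}\label{en}
\|\nabla V\|^2=\jb{\nabla V,\nabla Z_\rho}-\jb{Q,\nabla Z_\rho}.
\end{equation}
We have $\|V\|_{H^1(B_2)}\lesssim\|\nabla V\|+|a|$. So \eqref{en} with $\rho=1$ yields $\|\nabla V\|\lesssim|a|$.

Next take $w=\widetilde Y$, where $Y=\cR^{-1}V^{\ne}$. We have $\jb{\nabla V,\nabla Y}=0$, $-\jb{\cR V,Y}=\|V^{\ne}\|^2$ and $\|\nabla Y\|\lesssim|a|$. By \eqref{cut}, the difference $Y-\widetilde Y$ contributes $O(a^2)$ to \eqref{st}. Hence $|a|\|V^{\ne}\|^2\lesssim a^2\|V^{\ne}\|+a^2$. Altogether,
\begin{equation}\label{bd}
\|\nabla V\|+\|f\|_\infty\lesssim|a|,\qquad\|V^{\ne}\|\lesssim|a|^{1/2},\qquad\|V^{\ne}\|_4\lesssim|a|^{3/4}.
\end{equation}

Both test fields are also admissible for the problem in $\Omega\cap B_R$ with $V=0$ on $\pa B_R$, where $R>2$. The first bound gives a solution of that problem by Leray's method, and \eqref{bd} holds uniformly in $R$. A weak limit as $R\to\infty$ is a steady flow.

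\smallskip
\emph{Step 2. Decay of the vorticity.}
The vorticity $\zeta=\curl V$ is smooth in $r>1$, and there
\begin{equation}\label{vor}
-\Delta\zeta-a\pa_\theta\zeta+V\cdot\nabla\zeta=0 .
\end{equation}
Write $\zeta=\zeta_0(r)+\zeta^{\ne}$. Let $V_r$ be the radial component of $V^{\ne}$, and let $[\,\cdot\,]$ denote the angular mean. Averaging \eqref{vor} gives $\zeta_0'=[V_r\zeta^{\ne}]+{\rm const}/r$. The first term is integrable on $(1,\infty)$ and $\zeta_0\in L^2$. So the constant vanishes, and
\begin{equation}\label{rad}
\zeta_0(r)=-\int_r^\infty[V_r\zeta^{\ne}]\,d\rho .
\end{equation}

For large $N$ put $g=\big(\min\{|a|^{1/2}r,\,2N-|a|^{1/2}r\}-1\big)_+^3$. This weight has compact support in $r>1$, and $|\nabla g|\le3|a|^{1/2}g^{2/3}$. Let
\[
X^2=\|g\nabla\zeta^{\ne}\|^2+|a|\|g\zeta^{\ne}\|^2,\qquad X_1=\|\zeta^{\ne}\nabla g\| .
\]
Then $\|g\zeta^{\ne}\|_4\lesssim|a|^{-1/4}(X+X_1)$.

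We multiply \eqref{vor} by $g^2(\zeta^{\ne}+\operatorname{sgn}(a)\,\pa_\theta^{-1}\zeta^{\ne})$ and integrate. The first two terms give $X^2+O(XX_1)$. By \eqref{rad}, the last term of \eqref{vor} equals $V\cdot\nabla\zeta^{\ne}+V_r[V_r\zeta^{\ne}]$. Its contribution is at most a constant times
\[
\|f\|_\infty X\|g\zeta^{\ne}\|+\|V^{\ne}\|_4X\|g\zeta^{\ne}\|_4+\|V^{\ne}\|_4^2\|g\zeta^{\ne}\|_4^2\lesssim|a|^{1/2}(X+X_1)^2 .
\]
Thus $X\lesssim X_1\lesssim|a|^{1/2}\|g\zeta^{\ne}\|^{2/3}\|\zeta\|^{1/3}$, which gives $\|g\zeta^{\ne}\|\lesssim\|\zeta\|\lesssim|a|$. Letting $N\to\infty$, we get $\|\jb{|a|^{1/2}x}^3\zeta^{\ne}\|\lesssim|a|$.

By \eqref{rad} and \eqref{bd}, $|\zeta_0(r)|\lesssim|a|^{3/2}r^{-1}(|a|^{1/2}r)^{-3}$ for $r\ge|a|^{-1/2}$. Therefore $\|\jb{|a|^{1/2}x}^2\zeta\|\lesssim|a|$. In particular,
\begin{equation}\label{wt}
\zeta\in L^1,\qquad\|\jb x^{7/4}\zeta\|\lesssim|a|^{1/8}.
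\end{equation}

\smallskip
\emph{Step 3. The leading term.}
Put $\alpha=(2\pi)^{-1}\int\zeta\,dx$, and let $\rho\to\infty$ in \eqref{en}. The first term on the right is $\int\zeta\curl Z_\rho\,dx$, which tends to $4\pi a\alpha$. In the second term only the symmetric part of $\nabla Z_\rho$ matters. It is $O(|a|)$ and is supported in $\rho\le r\le2\rho$. Since $|f|\le\|\zeta\|_1/r$, this term is $O(\|V^{\ne}\|_{L^2(r>\rho)})=o(1)$. Hence
\[
4\pi a\alpha=\|\nabla V\|^2 .
\]
As $2a^2|\cO|\le\|\nabla V\|^2\lesssim a^2$, we obtain $1\lesssim\alpha/a\lesssim1$.

Now $W=V-V_0$ satisfies $\int\curl W\,dx=0$, and $\|\jb x^{7/4}\curl W\|\lesssim|a|^{1/8}$ by \eqref{wt}. Since $\nabla W\in L^2$, the field $W$ differs from the Biot--Savart field of $\curl W$ by a constant. This constant is zero because $W^{\ne}\in L^2$.

Finally we use \cite[Proposition B.1]{GW02}: if $1<m<2$, $2<q<\infty$ and $\int\omega\,dx=0$, then the Biot--Savart field $w$ of $\omega$ satisfies $\|\jb x^{m-2/q}w\|_q\le C\|\jb x^m\omega\|$. The choice $m=7/4$, $q=4$ gives $\|\jb x^{5/4}W\|_4\lesssim|a|^{1/8}$. \qed

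\end{document}
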